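\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title[Multiplicities of automorphic representations]{Cohomology of locally symmetric spaces and multiplicities of automorphic representations of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected linear simple Lie group, real or complex, and let $\Gamma$ be a lattice in $G$. Let $\pi$ be an irreducible unitary representation which has non-zero cohomology with coefficients in an irreducible finite dimensional representation $V$. We prove that, unless $\pi$ is in the discrete series, its cuspidal multiplicity in $L^2(\Gamma\backslash G)$ is $O((\dim V)^{1-\delta})$, where $\delta>0$ depends only on $G$. Along a ray of highest weights $k\lambda$, regular or singular, we save a full factor $k$. We also prove a power saving for the Betti numbers of arbitrary congruence subgroups whose level is a power of a fixed prime. This extends theorems of Marshall, Hu and Fu on $GL_2$ to groups of every type. The main step is to find $p$-adic lattices in $V$ whose reductions are almost induced from deep congruence subgroups.
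\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected non-compact linear semisimple Lie group with Lie algebra $\g_0$. Fix a maximal compact subgroup $K$ and put $X=G/K$. For a lattice $\Gamma\subset G$ and $\pi\in\hat G$, write $m(\pi,\Gamma)$ for the multiplicity of $\pi$ in the cuspidal part of $L^2(\Gamma\backslash G)$, which is the whole space if $\Gamma$ is uniform. For every irreducible finite dimensional representation $V$ of $G$ there is an inclusion
\begin{equation}\label{matsushima}
\bigoplus_{\pi\in\hat G} H^i(\g_0,K;\pi\otimes V)^{\oplus m(\pi,\Gamma)}\hookrightarrow H^i(\Gamma;V).
\end{equation}
It is Matsushima's isomorphism when $\Gamma$ is uniform \cite[Ch. VII]{bw}, and is due to Borel \cite{borel81} in general.

Geometric cycles give non-zero classes on the right of \eqref{matsushima}, and so prove that some multiplicities are positive \cite{mira}, \cite{rs}. Paul \cite{paul} carried this out for complex simple Lie groups, which have no discrete series. Here we ask how large the multiplicities can be.

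Counting cochains gives the trivial bound $m(\pi,\Gamma)=O(\dim V)$, and discrete series representations attain it. The other cohomological representations are expected to be much rarer. The difficult case is that of the tempered representations of a group without discrete series. These are not isolated in the tempered spectrum, and the trace formula has given only logarithmic savings; see \cite{fgt}.

The known power savings for such representations are $p$-adic in origin. Calegari and Emerton \cite{ce} obtained one for a fixed $V$ and the principal congruence subgroups of level $\mathfrak p^n$; see also \cite{blls}. Marshall \cite{marshall} treated growing weights, and also non-principal levels, for $GL_2$ over a number field. Hu \cite{hu} improved the exponent in the weight, and Fu \cite{fu} obtained the bound which is sharp over imaginary quadratic fields. Marshall \cite{marshall3} also obtained a power saving in the weight for $GL_3$ over $\Q$. Guerrero S\'anchez and Jaikin-Zapirain \cite{gj} conjectured that $\dim H^i(\Gamma;V)/\dim V$ approximates the $L^2$-Betti number $b_i^{(2)}(\Gamma)$ with a controlled error, and proved this for subgroups of products of copies of $SL_2$. Our main results, Theorems \ref{th1}, \ref{th2} and \ref{th3}, apply to groups of every type.

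Let $\Phi$ be a set of simple roots of $\g_0^{\mathbb C}$, with fundamental weights $\varpi_\psi$. Let $V_\lambda$ be the irreducible representation with highest weight $\lambda=\sum_{\psi\in\Phi}\lambda_\psi\varpi_\psi$. Denote by $\|\lambda\|$ the largest integer $k$ such that each simple ideal of $\g_0^{\mathbb C}$ has a simple root $\psi$ with $\lambda_\psi\ge k$. Thus $\|\lambda\|=\max\lambda_\psi$ if $\g_0^{\mathbb C}$ is simple. Denote by $\lambda_{\min}$ the smallest \emph{non-zero} coordinate $\lambda_\psi$.

\begin{theorem}\label{th1}
Let $\Gamma$ be a torsion-free lattice in $G$, and let $d=\dim G$. There is a constant $C$ such that, for all $i$ and all irreducible representations $V_\lambda$ of $G$ with $\|\lambda\|>0$,
\[
\Big|\frac{\dim H^i(\Gamma;V_\lambda)}{\dim V_\lambda}-b_i^{(2)}(\Gamma)\Big|\le
C\min\Big\{\frac1{\|\lambda\|^{1/(d+1)}},\ \frac1{\lambda_{\min}}\Big\}.
\]
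\end{theorem}

The proof is in \S\ref{pf1}. The lattice need not be uniform or arithmetic. Recall that $b_i^{(2)}(\Gamma)=0$ unless $\operatorname{rank}G=\operatorname{rank}K$ and $2i=\dim X$ \cite{borel85}, \cite{gaboriau}. The first bound is uniform over the whole Weyl chamber. The second is stronger along rays, and it is sharp for $SL_2(\mathbb C)$.

\begin{theorem}\label{th2}
Let $\mathbf H$ be a simply connected, absolutely almost simple group over a number field $F$, with $\mathbf H(F\otimes\mathbb R)$ non-compact. Let $\Gamma\subset\mathbf H(F)$ be a torsion-free arithmetic subgroup and $\mathfrak p$ a finite place of $F$. There are $C,\delta>0$ such that, for every open subgroup $J\subset\mathbf H(F_{\mathfrak p})$ and all $i$, the group $\Gamma'=\Gamma\cap J$ satisfies
\[
|b_i(\Gamma')-b_i^{(2)}(\Gamma')|\le C\,[\Gamma:\Gamma']^{1-\delta}.
\]
If $F=\Q$, one has more generally, for all $\lambda$,
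\[
|\dim H^i(\Gamma';V_\lambda)-b_i^{(2)}(\Gamma')\dim V_\lambda|\le C\,\big([\Gamma:\Gamma']\dim V_\lambda\big)^{1-\delta}.
\]
\end{theorem}

The proof is in \S\ref{pf2}. The theorem covers, for instance, the groups $\Gamma_0(p^n)$ and $\Gamma_1(p^n)$ in any rank. For automorphic representations we deduce the following in \S\ref{pf3}.

\begin{theorem}\label{th3}
Suppose that $G$ is simple, real or complex, and let $\Gamma$ be a lattice in $G$. Let $\lambda\ne0$, and let $\pi\in\hat G$ be a representation outside the discrete series with $H^*(\g_0,K;\pi\otimes V_\lambda)\neq0$. Then
\[
m(\pi,\Gamma)\le C\,(\dim V_\lambda)^{1-\delta}\qquad\text{and}\qquad m(\pi,\Gamma)\le C\,\frac{\dim V_\lambda}{\lambda_{\min}},
\]
where $\delta>0$ depends only on $G$, and $C$ only on $\Gamma$.
\end{theorem}

All three theorems come from bounds for the cokernel of one non-zero element of an Iwasawa algebra, acting on a varying representation. This reduction is standard \cite{harris}, \cite{ce}, \cite{blls}, and is recalled in \S\ref{iwasawa}. Like Marshall, we then reduce a lattice in the representation modulo $p$. The new point is the choice of the lattice. A small $p$-adic group has free orbits on a flag variety, provided we use points over an extension of $\Q_p$. The sections which are integral near such an orbit form a lattice whose reduction is almost induced from a deep congruence subgroup (Proposition \ref{uniform}). In \S\ref{smooth} we make a similar construction in characteristic $p$, with a free orbit of valuations on a power series ring.

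The bound $1/\lambda_{\min}$ (Proposition \ref{ray}) follows Fu's strategy of passing to the completed enveloping algebras studied in \cite{aw1}. It requires that generalized Verma modules be faithful over the Iwasawa algebra. For Borel subalgebras this is the theorem of Ardakov and Wadsley \cite{aw2}, and when all the $\lambda_\psi$ are of comparable size the bound is close to what \cite{fu} and \cite{aw2} give together. Those two papers are also cited, for a different problem, in \cite{zehavi}. Free orbits give a short proof of faithfulness for all the parabolic subalgebras we need, so we do not rely on \cite{aw2}.

\section{Iwasawa algebra of a uniform pro-$p$ group}\label{iwasawa}

Let $\g$ be a semisimple Lie algebra of dimension $d$ over $\Q_p$, with simple ideals $\g_j$. Let $\G=\prod\G_j$ be the simply connected $\Q_p$-group with Lie algebra $\g$. Choose a $\Z_p$-lattice $\LL=\bigoplus\LL_j$ in $\g$ with $[\LL,\LL]\subset p^2\LL$, so small that $U=\exp\LL$ is an open uniform subgroup of $\G(\Q_p)$. Put $U_n=\exp(p^n\LL)$.

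We use the following facts from \cite[Ch. 4, 7, 9]{ddms}. The group $U$ is torsion-free. The subgroup $U_n$ is normal, and its cosets are the exponentials of the cosets of $p^n\LL$. The ring $\Lambda=\Z_p[[U]]$ of $\Z_p$-valued measures on $U$ is a noetherian domain. For the filtration by powers of the augmentation ideal,
\[
\operatorname{gr}\F_p[[U]]=\F_p[T_1,\dots,T_d],\qquad
\operatorname{gr}\F_p[U/U_n]=\F_p[T_1,\dots,T_d]/(T_1^{p^n},\dots,T_d^{p^n}).
\]

A \emph{representation} of $U$ will always be finite dimensional. It is either continuous over a finite extension of $\Q_p$, or has open kernel and is defined over a field of characteristic $p$. For $a\in\Lambda$ and a representation $W$, put
\[
\nu_a(W)=\dim W/aW .
\]
This number is unchanged by extension of scalars. It is subadditive in short exact sequences, and does not increase on passing to a quotient. In characteristic zero we have $\nu_a(W)\le\nu_a(\bar L)$ for the reduction $\bar L$ of any $U$-stable lattice $L\subset W$.

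\begin{lemma}\label{induced}
Let $a\in\Lambda\setminus p\Lambda$, and let $W\ne0$ be a representation induced from an open subgroup $U'\subset U$. Then
\[
\frac{\nu_a(W)}{\dim W}\le\frac{\nu_a(\F_p[U/U'])}{[U:U']} .
\]
If $U'\subset U_n$, then $\nu_a(W)\le c(a)\,p^{-n}\dim W$, where $c(a)$ depends only on $a$.
\end{lemma}

\begin{proof}
By reducing an induced lattice, we may assume that the characteristic is $p$. A representation of the pro-$p$ group $U'$ is then a successive extension of trivial ones. So $W$ is a successive extension of permutation modules on $U/U'$, which gives the first assertion.

For the second we may take $U'=U_n$. Let $T^{\mathbf e}$ be the leading monomial, for some monomial order, of the symbol of $a\bmod p$. Then $\nu_a(\F_p[U/U_n])$ is at most the number of monomials with all exponents less than $p^n$ which are not divisible by $T^{\mathbf e}$. This is at most $|\mathbf e|\,p^{n(d-1)}$.
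\end{proof}

\begin{proposition}\label{reduction}
Let $\Gamma\subset U$ be a subgroup with a finite classifying space. There are $a\in\Lambda\setminus p\Lambda$ and $C>0$ such that, for all $i$ and all representations $W$ of $U$ in characteristic zero,
\[
|\dim H^i(\Gamma;W)-b_i^{(2)}(\Gamma)\dim W|\le C\,\nu_a(W).
\]
\end{proposition}

\begin{proof}
Let $A$ be a matrix over $\Lambda$ with $l$ columns, of rank $r$ over the skew field of fractions of $\Lambda$. Clearing denominators, we find matrices $B,B'$ over $\Lambda$ and $a'\neq0$ with $BAB'=a'I_r$. Hence the rank of $A$ on $W^l$ is at least $r\dim W-r\nu_{a'}(W)$. Apply the same argument to a matrix $A'$ of rank $l-r$ with $AA'=0$. It shows that the rank of $A$ on $W^l$ is at most $r\dim W+l\nu_{a''}(W)$, for some $a''\ne0$.

The groups $H^i(\Gamma;W)$ are computed by finitely many matrices over $\Z[\Gamma]$. Let $a$ be the product of all the corresponding elements $a'$ and $a''$, divided by the largest possible power of $p$. We obtain the inequality with some integer $\beta_i$ in place of $b_i^{(2)}(\Gamma)$.

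Now take $W=\Q_p[U/U_n]$. By Lemma \ref{induced}, $b_i(\Gamma\cap U_n)/[\Gamma:\Gamma\cap U_n]$ tends to $\beta_i$. By L\"uck's approximation theorem \cite{luck}, the limit is $b_i^{(2)}(\Gamma)$.
\end{proof}

From now on $a$ denotes a fixed element of $\Lambda\setminus p\Lambda$. The constants implied by $\ll$ may depend on $U$ and $a$.

\section{Algebraic representations of a semisimple $p$-adic group}\label{algebraic}

Let $E_0$ be a finite extension of $\Q_p$ which splits $\G$, with $E_0=\Q_p$ if $\G$ is split. Let $E$ be the unramified extension of $E_0$ of degree $d$, with ring of integers $\OO_E$ and residue field $k_E$. Put $f=[E:\Q_p]$. We use the notation $\Phi$, $V_\lambda$, $\lambda_{\min}$ for $\G$ over $E_0$. Here $\|\lambda\|$ is the largest $k$ such that each $\g_j\otimes E_0$ has a simple root $\psi$ with $\lambda_\psi\ge k$.

Suppose that $\mu$ is dominant and $\mu_\psi\le\epsilon\lambda_\psi$ for all $\psi$, where $\epsilon\le1$. Replacing $\lambda$ by $\lambda-\mu$ multiplies each factor of Weyl's dimension formula by at least $1-\epsilon$. So
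\begin{equation}\label{weyl}
\dim V_\lambda-\dim V_{\lambda-\mu}\le d\epsilon\dim V_\lambda .
\end{equation}

\subsection{Generic points and interpolation}

\begin{lemma}\label{generic}
Let $\xi$ be a non-zero linear form on $\g_j\otimes E_0$. Every open subgroup of $\G_j(E)$ contains an element $y$ such that the $\Q_p$-linear map
\[
\g_j\longrightarrow E,\qquad Y\longmapsto\xi(\Ad(y)Y),
\]
is injective.
\end{lemma}

\begin{proof}
Attach to $Y\in\g_j$ the regular function $y\mapsto\xi(\Ad(y)Y)$. The elements $Y$ which give the zero function form a proper ideal of $\g_j$, so this assignment is injective. Let $h_1,\dots,h_e$, with $e\le d$, be a basis of the $E_0$-span of these functions. It is enough to make the values $h_i(y)$ linearly independent over $E_0$.

This means that the matrix $(h_i(\tau y))$ has rank $e$, where $\tau$ runs over the $d$ embeddings of $E$ over $E_0$. That is a Zariski open condition on $\mathrm{Res}_{E/E_0}\G_j$. Over the algebraic closure this group is $\G_j^d$, and the open set is non-empty because the $h_i$ are linearly independent. An open subgroup of the group of $E_0$-points is Zariski dense, so it meets this set.
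\end{proof}

\begin{lemma}\label{lagrange}
For every function $\chi:(\OO_E/p^n)^l\to k_E$ there is a polynomial over $E$, of degree less than $p^{fn}$ in each variable, which maps $\OO_E^l$ to $\OO_E$ and reduces to $\chi$.
\end{lemma}

\begin{proof}
It is enough to treat $l=1$ and the indicator function of one class. Let $S$ be a set of representatives for $\OO_E/p^n$. For $s\in S$ put $P_s(z)=\prod_{t\ne s}(z-t)/(s-t)$. The number $\prod_{t\neq s}|s-t|$ does not depend on $s$. If $z\equiv s \pmod{p^n}$, every factor of $P_s(z)$ reduces to $1$. If $z\equiv s'\ne s$, then $|P_s(z)|=|z-s'|/|s'-s|<1$.
\end{proof}

\subsection{A bound uniform in the highest weight}

\begin{proposition}\label{uniform}
Suppose that $U$ is sufficiently small, in terms of $\G$ alone. For every dominant $\lambda$ with $\|\lambda\|>0$, and every representation $Z$ of $U$ in characteristic zero,
\[
\nu_a(V_\lambda\otimes Z)\ll\|\lambda\|^{-1/(f+1)}\dim(V_\lambda\otimes Z).
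\]
\end{proposition}

\begin{proof}
By the Borel--Weil theorem, we may identify $V_\lambda$ with the space of $\phi\in E[\G]$ such that $\phi(gb)=\lambda(b)^{-1}\phi(g)$ for $b$ in the negative Borel subgroup. The group acts by left translation, and $V_\lambda V_\mu\subset V_{\lambda+\mu}$.

For each $j$ choose a simple root $\psi_j$ of $\g_j\otimes E_0$ with $\lambda_{\psi_j}\ge\|\lambda\|$. There are finitely many possible choices, so we may regard the $\psi_j$ as fixed.

\emph{Step 1: coordinates on an orbit.}
The space $V_{\varpi_{\psi_j}}$ consists of functions on $\G_j$. It contains a function equal to $1$ at the identity. It also contains a function, defined over $E_0$, which vanishes at the identity and has a non-zero differential $\xi_j$ there. By Lemma \ref{generic}, choose $y_j\in\G_j(E)$ such that $\xi_j\circ\Ad(y_j^{-1})$ is injective on $\g_j$. Let $w_j$ and $x_j$ be the left translates of these two functions by $y_j$. Put $z_j=x_j/w_j$ and $y=(y_j)$.

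The map $Y\mapsto(z_j(\exp(Y)y))_j$ is $\Q_p$-analytic near $0\in\g$, and its differential at $0$ is injective. So, if $U$ is small enough, we have $|w_j|=1$ and $|z_j|\le1$ on $Uy$, and there is an integer $c\ge0$ such that, for all $n$ and all $u,u'\in U$,
\begin{equation}\label{separate}
z_j(uy)\equiv z_j(u'y)\pmod{p^{n+c}}\ \text{ for all } j\quad\Longrightarrow\quad uU_n=u'U_n .
\end{equation}

\emph{Step 2: approximate idempotents.}
Fix $n$. Take a compact open neighbourhood $\Omega$ of $y$ in $\G(E)$, so small that
\[
|w_j(u\omega)|=1,\qquad z_j(u\omega)\equiv z_j(uy)\pmod{p^{n+c}}\qquad(u\in U,\ \omega\in\Omega).
\]
By \eqref{separate}, the compact set $U\Omega$ is the disjoint union of the sets $s\Omega$, $s\in U/U_n$. Moreover the indicator function of $s\Omega$ is a function of the residues $z_j \bmod p^{n+c}$.

Put $t=p^{f(n+c)}$, $\mu=t\sum_j\varpi_{\psi_j}$ and $w=\prod_j w_j^t\in V_\mu$. Apply Lemma \ref{lagrange} to these indicator functions and multiply by $w$. We obtain $e_s\in V_\mu$ such that $e_s/w$ is integral on $U\Omega$ and reduces to the indicator function of $s\Omega$.

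\emph{Step 3: the lattice.}
Assume that $t\le\|\lambda\|$, so that $\lambda-\mu$ is dominant. Let
\[
L_\lambda=\{\phi\in V_\lambda:\ \phi(U\Omega)\subset\OO_E\}.
\]
This is a $U$-stable lattice, because $U\Omega$ is compact and Zariski dense. Its reduction $\bar L_\lambda$ is a space of $k_E$-valued functions on $U\Omega$. Let $I_s\subset\bar L_\lambda$ be the subspace of functions supported on $s\Omega$. The group $U$ permutes the $I_s$ as it permutes the cosets. So the submodule $I=\bigoplus_s I_s$ is induced from $U_n$.

For $\phi\in\bar L_{\lambda-\mu}$ we have $e_s\phi\in I_s$, and therefore $w\phi=\sum_s e_s\phi$ lies in $I$. The reduction of $w$ vanishes nowhere, so $\dim I\ge\dim V_{\lambda-\mu}$.

Let $\bar Z$ be the reduction of a stable lattice in $Z$, after extending scalars if necessary. Then $I\otimes\bar Z$ is also induced from $U_n$. By Lemma \ref{induced} and \eqref{weyl},
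\[
\frac{\nu_a(V_\lambda\otimes Z)}{\dim(V_\lambda\otimes Z)}\le\frac{c(a)}{p^{n}}+\frac{d\,p^{f(n+c)}}{\|\lambda\|}.
\]
This inequality is trivially true when $t>\|\lambda\|$. Now choose $n$ with $p^n\le\|\lambda\|^{1/(f+1)}<p^{n+1}$.
\end{proof}

\subsection{The bound on a face of the Weyl chamber}

In this subsection $p$ is odd and $\G$ is a Chevalley group, with Chevalley lattice $\g_{\Z_p}$. We assume that $\LL\subset p^2\g_{\Z_p}$.

\begin{proposition}\label{ray}
For every dominant $\lambda$ with $\|\lambda\|>0$, we have $\nu_a(V_\lambda)\ll\dim V_\lambda/\lambda_{\min}$.
\end{proposition}

\begin{proof}
We may fix the set $\Phi'=\{\psi:\lambda_\psi\ne0\}$, which contains a root of each $\g_j$. Let $Q$ be the standard parabolic subgroup whose Levi factor has simple roots $\Phi\setminus\Phi'$. Let $\mathfrak q$ be its Lie algebra and $\mathfrak n$ the nilradical of the opposite parabolic subalgebra. Let $X_1,\dots,X_N$ be the Chevalley basis of $\mathfrak n$.

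Let $\OO\supset\OO_E$ be the ring of Witt vectors of $\overline{\F}_p$. Let $\UU$ be the $p$-adic completion of the enveloping algebra of the $\OO$-Lie algebra $p\g_\OO$. The group $\G(\OO)$ acts on $\UU$ by $\Ad$, and $\UU/p\UU$ is commutative. The exponential series gives a homomorphism $\exp(p^2\g_\OO)\to1+p\UU$, and hence a continuous homomorphism $\Lambda\to\UU$. It is compatible with the actions on the $V_\lambda$.

A $p$-adic weight $\kappa\in\bigoplus_{\psi\in\Phi'}\Z_p\varpi_\psi$ is a character of $\mathfrak q$. Put
\[
M_\kappa=\UU\Big/\sum_{Y\in\mathfrak q_\OO}\UU\cdot\big(pY-p\kappa(Y)\big),
\]
and let $v$ be the image of $1$. Put $x_i=pX_i$. By the Poincar\'e--Birkhoff--Witt theorem, the vectors $x^{\mathbf m}v=x_1^{m_1}\cdots x_N^{m_N}v$ form a topological basis of $M_\kappa$. Also $M_\kappa/p=\overline{\F}_p[x_1,\dots,x_N]$. By definition, $M_\kappa/p^r$ depends only on $\kappa\bmod p^r$.

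\emph{Step 1: some conjugate of $a$ does not annihilate $M_\kappa$.}
For each $j$, apply Lemma \ref{generic} to a non-zero linear form on $\g_j$ which vanishes on $\mathfrak q\cap\g_j$. We get $y\in\G(\OO_E)$ such that $\Ad(y)\g$ meets $\mathfrak q\otimes E$ only in $0$. Taking logarithms shows that $yUy^{-1}\cap Q(E)=1$.

For $u\in U$, the Iwahori decomposition gives
\[
yuy^{-1}=\exp(t_1(u)x_1)\cdots\exp(t_N(u)x_N)\exp Y(u),
\]
with $t_i(u)\in p\OO_E$ and $Y(u)\in p^2\mathfrak q_{\OO_E}$. The continuous map $\mathbf t=(t_i)$ is injective on $U$, since it determines the coset $yuy^{-1}Q$. The coefficient of $x^{\mathbf m}v$ in $(\Ad(y)a)v$ is
\[
\frac1{\mathbf m!}\int_U \mathbf t(u)^{\mathbf m}\,e^{\kappa(Y(u))}\,da(u).
\]
As $a\notin p\Lambda$, the measure of some open coset in $U$ is a unit. By Lemma \ref{lagrange}, some polynomial in $\mathbf t$ is integral on $U$ and reduces to the indicator function of that coset. Since $e^{\kappa(Y(u))}\equiv1\pmod p$, the integral of this polynomial is a unit. So the coefficients do not all vanish.

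\emph{Step 2: the symbol of $a$.}
For $r\ge0$, let $\mathcal I_r$ be the set of $b\in\UU$ such that $(\Ad(g)b)M_\kappa\subset p^rM_\kappa$ for all $g\in\G(\OO)$. It is a $\G(\OO)$-stable $\OO$-submodule containing $p^r\UU$.

We claim that $[X_i,\mathcal I_r]\subset\mathcal I_r$. Modulo $p^r$, the element $\Ad(\exp tX_i)b$ is a polynomial in $t$ with linear coefficient $[X_i,b]$. The residue field of $\OO$ is infinite, so the coefficients of a polynomial are $\OO$-linear combinations of its values on $\OO$. This proves the claim.

By Step 1 there is a largest $r$ with $a\in\mathcal I_r$. Choose a conjugate $b=\Ad(g)a$ with $bM_\kappa\not\subset p^{r+1}M_\kappa$. The operator $p^{-r}b$ preserves $M_\kappa$. It commutes with each $x_i$ modulo $p$, because $[x_i,b]=p[X_i,b]\in p\mathcal I_r$. So it acts on $M_\kappa/p$ as multiplication by a non-zero polynomial $\sigma(x_1,\dots,x_N)$.

The same $b$, $r$ and $\sigma$ serve for every weight congruent to $\kappa$ modulo $p^{r+1}$. The space of weights $\kappa$ is compact. It is therefore enough to prove the proposition for the $\lambda$ in one such congruence class.

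\emph{Step 3: counting.}
Make an $\OO$-linear change of the basis $X_1,\dots,X_N$ so that $\sigma$ is a scalar multiple of a monic polynomial in $x_1$, say of degree $e$. Extend the scalars of $V_\lambda$ to $\OO[1/p]$, and let $v_\lambda$ be a highest weight vector. The image $L$ of the map $M_\lambda\to V_\lambda$ sending $v$ to $v_\lambda$ is a lattice stable under $p^{-r}b$. The operators $a$ and $b$ on $V_\lambda$ are conjugate. Hence
\[
\nu_a(V_\lambda)\le\dim\bar L/\sigma\bar L\le e\dim V',
\]
where $V'$ is the span of the vectors $X_2^{m_2}\cdots X_N^{m_N}v_\lambda$.

The space $V'$ is also spanned by the vectors $\exp(t_2X_2)\cdots\exp(t_NX_N)v_\lambda$. The corresponding points of the $N$-dimensional variety $\G/Q$ lie in a proper closed subset, which does not depend on $\lambda$. For dominant $\mu$ supported on $\Phi'$, regard $V_\mu^*$ as the space of sections of a line bundle on $\G/Q$. Choose $\mu$ and a non-zero $s\in V_\mu^*$ which vanishes on that closed subset.

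We may assume that $\lambda-\mu$ is dominant, since otherwise $\lambda_{\min}$ is bounded. The subspace $s\cdot V_{\lambda-\mu}^*\subset V_\lambda^*$ annihilates $V'$. So $\dim V'\le\dim V_\lambda-\dim V_{\lambda-\mu}$, and \eqref{weyl} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}\label{pf1}

Let $\G$ be the simply connected Chevalley group with Lie algebra $\g_0^{\mathbb C}$. The group $G$ is the quotient of an analytic subgroup of $\G(\mathbb C)$ by a finite subgroup. The inverse image $\tilde\Gamma$ of $\Gamma$ is finitely generated, so it lies in $\G(A)$ for a finitely generated ring $A\subset\mathbb C$. By Cassels' theorem \cite{cassels}, $A$ embeds in $\Z_p$ for some odd prime $p$. The representations $V_\lambda$ are defined over $\Q$, so we may compute the dimensions of cohomology groups over $\Q_p$.

Choose $U\subset\G(\Z_p)$ small enough for Propositions \ref{uniform} and \ref{ray}. Here $f=d$. The group $\Gamma_0=\tilde\Gamma\cap U$ is torsion-free, so it maps isomorphically onto a subgroup of finite index in $\Gamma$. Both $\Gamma$ and $\Gamma_0$ have finite classifying spaces \cite[\S13]{bgs}.

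Suppose that $b_i^{(2)}(\Gamma)=0$. Then $b_i^{(2)}(\Gamma_0)=0$, and Proposition \ref{reduction} gives
\[
\dim H^i(\Gamma;V_\lambda)\le\dim H^i(\Gamma_0;V_\lambda)\le C\nu_a(V_\lambda).
\]
Propositions \ref{uniform} and \ref{ray} now give the two bounds. At most one degree has $b_i^{(2)}(\Gamma)\neq0$. The theorem follows in that degree from the identity
\[
\sum_i(-1)^i\dim H^i(\Gamma;V_\lambda)=\chi(\Gamma)\dim V_\lambda=\sum_i(-1)^ib_i^{(2)}(\Gamma)\dim V_\lambda .
\]
This completes the proof.

\section{Smooth representations of a simple $p$-adic group}\label{smooth}

In this section $p$ is arbitrary and $\g$ is simple over $\Q_p$. The \emph{level} of a representation with open kernel is the least $m$ such that $U_m$ acts trivially.

\begin{proposition}\label{level}
There is $\eta>0$, depending only on $d$, with the following property. If $\rho$ is an absolutely irreducible representation of $U$ of level $m$, and $Z$ is any representation, both in characteristic zero, then
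\[
\nu_a(\rho\otimes Z)\ll p^{-\eta m}\dim(\rho\otimes Z).
\]
\end{proposition}

We first treat permutation modules which come from affine actions. We then find such an action inside a coadjoint orbit.

\subsection{Affine actions}

\begin{lemma}\label{affine}
Let $N\ge2$ and $2\le s<h$. Let an open subgroup $P\subset U$ act on $A=(\Z/p^h)^N$ by affine maps, with linear part $\theta$. Suppose that $\theta(g)\equiv1\pmod{p^2}$ for all $g\in P$, and that $\theta(g)\equiv1\pmod{p^s}$ implies $g\in U_n$. Then $W=\operatorname{Ind}_P^U\F_p[A]$ satisfies
\[
\nu_a(W)\le\big(c(a)\,p^{-n}+(1+c(a))\,\epsilon\big)\dim W,\qquad \epsilon=N^Np^{s(2N^2+1)-h}.
\]
\end{lemma}

\begin{proof}
Extend the scalars to $\F=\F_p(\omega_2,\dots,\omega_N,\zeta_2,\dots,\zeta_N)$, where the $\omega_k$ and $\zeta_k$ are indeterminates. Put $\omega_1=1$. Let $R=\F[[b_1,\dots,b_N]]$, with maximal ideal $\mathfrak m$. Then $\F[A]=R/I$, where $I=(b_1^{p^h},\dots,b_N^{p^h})$. Translations act by multiplication by the elements $\prod(1+b_i)^{\tau_i}$. A matrix $g\in GL_N(\Z_p)$ acts on $R$ by the automorphism $1+b_k\mapsto\prod_i(1+b_i)^{g_{ik}}$.

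Put $\Theta_j=1+p^jM_N(\Z_p)$. For $g=1+p^jM\in\Theta_j$ we have
\begin{equation}\label{frobenius}
g(b_k)\equiv b_k+\sum_iM_{ik}\,b_i^{p^j}\pmod{\mathfrak m^{p^j+1}}.
\end{equation}

\emph{Step 1: a free orbit of valuations.}
Use the coordinates $b_1$ and $y_k=b_k-\omega_kb_1$ for $2\le k\le N$. Let $v$ be the monomial valuation with $v(b_1)=1$ and $v(y_k)=p^s$. By \eqref{frobenius}, $\Theta_s$ preserves $v$, and $\Theta_{s+1}$ acts trivially on $\operatorname{gr}_vR$.

Put $x=\sum_{k\ge2}\zeta_ky_k$, so that $v(x)=p^s$. Let $g=1+p^jM$ with $2\le j<s$ and $M\not\equiv0\pmod p$. In the new coordinates, the coefficient of $b_1^{p^j}$ in $g(x)$ is
\[
\sum_{k\ge2}\zeta_k(\ell_k-\omega_k\ell_1),\qquad\text{where }\ \ell_k=\sum_iM_{ik}\,\omega_i^{p^j}.
\]
The $\ell_k$ are $p$-th powers in $\F$, not all zero, and $\omega_2$ is not a $p$-th power. So this coefficient is non-zero, and $v(g(x))<v(x)$.

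Let $\Xi=\Theta_2/\Theta_s$, with representatives $g_\gamma$, and put $v_\gamma=v\circ g_\gamma^{-1}$. We have shown that $v_\gamma(x)<v(x)$ for $\gamma\ne1$. Let $e=\prod_{\gamma\ne1}g_\gamma(x)$. Then
\[
v_\beta(e)=\sum_{\gamma\in\Xi}v_\gamma(x)-v_\beta(x)\qquad(\beta\in\Xi).
\]
So $t=v(e)$ satisfies $t<v_\beta(e)$ for all $\beta\neq1$, and $t\le p^s|\Xi|$.

\emph{Step 2: the filtration.}
Let $F^j$ be the ideal of $\phi\in R$ with $v_\gamma(\phi)\ge j$ for all $\gamma$. It is stable under $\Theta_2$. For $\mathfrak a=R$ or $I$, put $\mathfrak a_j=(\mathfrak a\cap F^j)/(\mathfrak a\cap F^{j+1})$. There is an embedding
\[
\mathfrak a_j\hookrightarrow\bigoplus_{\gamma\in\Xi}\operatorname{gr}^j_{v_\gamma}R .
\]
Let $\mathfrak a_j'\subset\mathfrak a_j$ be the sum of the intersections of $\mathfrak a_j$ with the summands.

For $\phi\in\mathfrak a_{j-t}$, the product $g_\gamma(e)\phi\in\mathfrak a_j$ lies in the summand $\gamma$. Each $\operatorname{gr}_{v_\gamma}R$ is a domain. So $\phi\mapsto\sum_\gamma g_\gamma(e)\phi$ is an injection $\mathfrak a_{j-t}\to\mathfrak a_j'$.

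Put $j_0=Np^{s+h}$. Then $F^{j_0}\subset\mathfrak m^{Np^h}\subset I$. For $j<j_0$, counting monomials gives $\dim\mathfrak a_j\le|\Xi|(Np^h)^{N-1}$. As $|\Xi|\le p^{sN^2}$, a telescoping sum gives
\begin{equation}\label{defect}
\sum_{j<j_0}\dim\mathfrak a_j/\mathfrak a_j'\le\sum_{j<j_0}(\dim\mathfrak a_j-\dim\mathfrak a_{j-t})\le t\,|\Xi|\,(Np^h)^{N-1}\le\epsilon|A|.
\end{equation}

\emph{Step 3: conclusion.}
The $P$-module $\F[A]$ has a filtration with quotients $R_j/I_j$, $j<j_0$. Translations and $\Theta_h$ act trivially on each $\mathfrak a_j$, so $P$ acts on $\mathfrak a_j$ through $\theta$. The module $R_j'/I_j'$ is graded by $\Xi$, and $P$ permutes the summands through its image in $\Xi$. It is therefore induced from the kernel of $P\to\Xi$, which lies in $U_n$.

The natural map $R_j'/I_j'\to R_j/I_j$ has kernel of dimension at most $\dim I_j/I_j'$, and cokernel of dimension at most $\dim R_j/R_j'$. Sum over $j<j_0$ and induce to $U$. By \eqref{defect}, the source has dimension at most $(1+\epsilon)\dim W$, and the cokernel has dimension at most $\epsilon\dim W$. Apply Lemma \ref{induced} to the source.
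\end{proof}

\subsection{Coadjoint orbits}

Let $\LL^*$ be the dual lattice of $\LL$. We write $Y\xi$ and $g\xi$ for the coadjoint actions of $\LL$ and $U$.

\begin{lemma}\label{faithful}
There is an integer $c\ge0$ with the following property. Let $\xi\in\LL^*\setminus p\LL^*$, $Y'\in\LL$ and $s\ge c$. If $Y'(Y\xi)\in p^s\LL^*$ for all $Y\in\LL$, then $Y'\in p^{s-c}\LL$.
\end{lemma}

\begin{proof}
Identify $\g^*$ with $\g$ by the Killing form. By compactness, it is enough to show that $\operatorname{ad}Y'\circ\operatorname{ad}\xi\neq0$ for all non-zero $Y',\xi\in\g$. Such elements have non-zero projections to every simple ideal of $\g\otimes\overline{\Q}_p$. So we may work with a simple Lie algebra over an algebraically closed field.

The pairs of lines $([Y'],[\xi])$ with $\operatorname{ad}Y'\circ\operatorname{ad}\xi=0$ form a projective variety stable under the adjoint group. If it were non-empty, it would contain a point fixed by a Borel subgroup. Both lines would then be spanned by a highest root vector $X_0$. But $(\operatorname{ad}X_0)^2\neq0$.
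\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
We may assume that $m$ is large. Put $m_1=\lfloor m/2\rfloor$. The group $U_{m-m_1}/U_m$ is abelian, and is $U$-equivariantly isomorphic to $\LL/p^{m_1}\LL$. A character of it which occurs in $\rho$ is non-trivial on $U_{m-1}$. So it is given by some $\xi\in\LL^*\setminus p\LL^*$. Let $S(l)\subset U$ be the stabilizer of $\xi\bmod p^l$. By Clifford theory, $\rho$ is induced from $S(m_1)$, after a finite extension of scalars.

Let $p^{e_1},\dots,p^{e_d}$, with $e_i\le\infty$, be the elementary divisors of the map $\LL\to\LL^*$, $Y\mapsto Y\xi$. This map is alternating, so the finite $e_i$ occur in pairs. Put $h=\lfloor m_1/(2d+2)\rfloor$. There is $l\in\{h,2h,\dots,(d+1)h\}$ such that no $e_i$ lies strictly between $l-h$ and $l$.

Let $B$ be the image of $\LL\xi$ in $\LL^*/p^l\LL^*$. By the choice of $l$, the group $A=B/p^hB$ is free over $\Z/p^h$, of even rank $N\le d$. Lemma \ref{faithful} shows that $B\neq0$ once $h>c$. So $N\ge2$.

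Put $P=S(2l)U_l$. For $Y\in\LL$ we have
\[
\exp(p^lY)\xi\equiv\xi+p^lY\xi\pmod{p^{2l}}.
\]
So the $P$-orbit of $\xi\bmod p^{2l}$ is $\xi+p^lB$. Identify it with $B$. Then $U_l$ acts by translations and $S(2l)$ acts linearly. We obtain a transitive affine action of $P$ on $A$. Its linear part $\theta$ is trivial modulo $p^2$, because the surjection $\LL\to A$ is $S(2l)$-equivariant.

The stabilizer of $0\in A$ contains $S(2l)$, and hence $S(m_1)$. So $\rho\otimes Z$ is induced from this stabilizer. By Lemma \ref{induced}, it is enough to prove the required bound for $\operatorname{Ind}_P^U\F_p[A]$.

Put $s=\lfloor h/(2d^2+2)\rfloor$. Suppose that $g=\exp Y'\in S(2l)$ satisfies $\theta(g)\equiv1\pmod{p^s}$. Then $(g-1)(Y\xi)\in p^s\LL^*$ for all $Y\in\LL$. On $\LL^*$, the operator $Y'=\log g$ is an integral operator times $g-1$. So Lemma \ref{faithful} gives $g\in U_{s-c}$. Since $\theta$ is trivial on $U_l\subset U_s$, the same conclusion holds for $g\in P$.

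Now apply Lemma \ref{affine} with $n=s-c$. We have $\epsilon\le d^dp^{-s}$, so the bound there is $\ll p^{-s}\dim W$. This proves the proposition with $\eta^{-1}=8(d+1)(d^2+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}\label{pf2}

Let $p$ be the prime below $\mathfrak p$. The Lie algebra $\g$ of $\mathbf H(F_{\mathfrak p})$ is simple over $\Q_p$. By strong approximation, the closure of $\Gamma$ in $\mathbf H(F_{\mathfrak p})$ is open. Choose $U$ inside this closure, small enough for Proposition \ref{uniform}. Then $\Gamma_0=\Gamma\cap U$ is dense in $U$ and has finite index in $\Gamma$. Let $a$ be given by Proposition \ref{reduction} for $\Gamma_0$.

Put $W=\Q_p[U/(U\cap J)]$ and $D=\dim W$. The ratio $[\Gamma:\Gamma']/D$ lies between $1$ and $[\Gamma:\Gamma_0]$. Since $W$ is cyclic, its constituents of level at most $n$ have total dimension at most $p^{nd}$. Proposition \ref{level} therefore gives, for any $Z$,
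\[
\frac{\nu_a(W\otimes Z)}{\dim(W\otimes Z)}\ll\frac{p^{nd}}{D}+p^{-\eta n}.
\]
Taking $p^n\le D^{1/(d+1)}<p^{n+1}$, the right side is $\ll D^{-\eta/(d+1)}$.

Suppose that $b_i^{(2)}(\Gamma)=0$. By Shapiro's lemma and Proposition \ref{reduction},
\[
b_i(\Gamma')\le b_i(\Gamma'\cap U)=\dim H^i(\Gamma_0;W)\le C\nu_a(W).
\]
This gives the first assertion in degree $i$.

If $F=\Q$, the same argument bounds $\dim H^i(\Gamma';V_\lambda)$ by $C\nu_a(W\otimes V_\lambda)$. The estimate above saves a power of $D$. Proposition \ref{uniform}, with $Z=W$, saves a power of $\|\lambda\|$, and $\dim V_\lambda\le(1+\|\lambda\|)^d$. The geometric mean of the two bounds saves a power of $D\dim V_\lambda$.

The remaining degree, if there is one, is handled by the Euler characteristic as in \S\ref{pf1}. This completes the proof.

\section{Automorphic representations of a simple Lie group}

\subsection{Proof of Theorem \ref{th3}}\label{pf3}

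Multiplicities do not decrease on passing to a subgroup of finite index, so we may assume that $\Gamma$ is torsion-free.

There is a degree $i$ with $H^i(\g_0,K;\pi\otimes V_\lambda)\neq0$ and $b_i^{(2)}(\Gamma)=0$. This is clear if $\operatorname{rank}G>\operatorname{rank}K$. In the equal rank case, write $\g_0^{\mathbb C}=\mathfrak k\oplus\mathfrak s$ for the Cartan decomposition. By \cite[Th. 5.5, 5.6]{vz}, $\pi$ is attached to a $\theta$-stable parabolic subalgebra $\mathfrak l\oplus\mathfrak u$, and has cohomology in degree $\dim(\mathfrak u\cap\mathfrak s)$. Since $\pi$ is not in the discrete series, $\mathfrak l\not\subset\mathfrak k$, and this degree is less than $\frac12\dim X$.

Next, $\|\lambda\|=\max\lambda_\psi$. This holds by definition if $\g_0^{\mathbb C}$ is simple. If $G$ is complex, then $\g_0^{\mathbb C}$ has two simple ideals, which are exchanged by complex conjugation. As $\pi$ is unitary, $V_\lambda$ is isomorphic to its conjugate dual \cite[Ch. II, Prop. 6.12]{bw}. So the coordinates of $\lambda$ on the two ideals agree up to a permutation.

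Now \eqref{matsushima} and Theorem \ref{th1} give the second inequality. They also give
\[
m(\pi,\Gamma)\le C\,\|\lambda\|^{-1/(d+1)}\dim V_\lambda,\qquad d=\dim G.
\]
By Weyl's formula, $\dim V_\lambda\le(1+\|\lambda\|)^{d/2}$. So the first inequality holds with $\delta=2/(d(d+1))$. This completes the proof.

\begin{remark}
{\em
(i) Let $G$ be complex simple. The coefficient systems which occur in Theorem \ref{th3} have the form $V_\mu\otimes\overline{V_\mu^*}$, with $V_\mu$ holomorphic. Let $\Phi'$ be the support of $\mu\ne0$, and let $\mathfrak u_{\Phi'}$ be the nilradical of the corresponding parabolic subalgebra, as in \cite{paul}. Along the ray $k\mu$, Theorem \ref{th3} bounds the multiplicities by $O(k^{2\dim\mathfrak u_{\Phi'}-1})$. This holds for every lattice, and in particular for the three types of lattices in \cite{paul}.

(ii) For a subgroup of finite index in $SL_3(\Z)$ and $\lambda=k(\varpi_1+\varpi_2)$, we obtain $\dim H^*(\Gamma;V_\lambda)=O(k^2)$. The trivial bound is $O(k^3)$.

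(iii) The exponent in Proposition \ref{ray} cannot be improved on any ray. Indeed, if $u\in U$ is unipotent, its Jordan blocks on $V_{k\lambda}$ have length $O(k)$, so $\nu_{u-1}(V_{k\lambda})\gg\dim V_{k\lambda}/k$. For Bianchi groups the bound $1/\lambda_{\min}$ in Theorem \ref{th1} is attained by base change \cite{fgt}, \cite{fu}.

(iv) The proof of Theorem \ref{th1} uses the lattice property only to know that $\Gamma$ has a finite classifying space and to return from $\Gamma_0$ to $\Gamma$. So every subgroup of $\G(\mathbb C)$ with a finite classifying space has a subgroup of finite index which satisfies the same estimate.

(v) We do not determine the true order of growth of the multiplicities for groups of larger rank, and we do not expect our exponents to be sharp there. The method also does not apply to congruence subgroups whose level is a prime tending to infinity.
}
\end{remark}

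\end{document}
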